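# Zero-Cost Implementation in Undirected Networks: The Price of Stability Is Unbounded

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper studies an interested party who wants self-interested agents to build a cheap network. Each agent buys a path between two vertices of an undirected graph, and the users of an edge split its cost equally. The party may promise payments, as in the theory of $k$-implementation, but wants to pay nothing in the end. The best approximation to the optimal network that she can guarantee is the price of stability of the game. Whether this quantity is bounded by a constant has been open since these games were introduced in 2004, and the best lower bound has been about $2.245$. We prove that it is unbounded: with $n$ agents it is $\Omega(\log\log n/\log\log\log n)$. Together with a recent upper bound of $O((\log\log n)^2)$, this shows that the price of stability is polynomial in $\log\log n$. The proof uses auxiliary agents who destabilize every cheap network, take no part in the network that results, and can therefore be shared among many copies of a game. In the games we construct, a vanishing payment suffices to implement a network within a constant factor of the optimum.

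## 1. Introduction

Monderer and Tennenholtz (2004) introduced an interested party who cannot change the rules of a game, but can commit to non-negative payments. She $k$-implements a set of outcomes if every profile of undominated strategies lies in the set and costs her at most $k$. They showed that a single profile can be implemented at no cost exactly when it is a Nash equilibrium, and they asked how the cost of implementation affects economic efficiency. The first case of this question is $k=0$: how good an outcome can be had for free?

We consider this question for the network design games of Anshelevich et al. (2008), where the users of an edge share its cost equally. Here it asks for the *price of stability*, the ratio between the cost of the best equilibrium and the cost of the best network. Anshelevich et al. proved that with $n$ players this ratio is at most $H(n)=1+\frac12+\dots+\frac1n$, and that the bound is tight in directed graphs. They left the undirected case open.

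There has been much progress on upper bounds. For broadcast games, in which every vertex must be connected to a common root, the work of Fiat et al. (2006) and Lee and Ligett (2013) led to a constant bound (Bilò, Flammini, & Moscardelli, 2020). For multicast games, in which only some vertices must be connected to the root, Li (2009) proved $O(\log n/\log\log n)$, and Freeman, Haney, and Panigrahi (2016) proved a constant bound for quasi-bipartite graphs. For arbitrary terminal pairs, $H(n)$ was improved slightly by Disser et al. (2012) and Mamageishvili et al. (2014). A recent preprint (*Random Group Rerouting*, 2026) obtains $O(\log\log n)$ for multicast games and $O((\log\log n)^2)$ in general.

Lower bounds have remained small constants. The best is about $2.245$ (Bilò, Caragiannis, Fanelli, & Monaco, 2013). We prove that the price of stability is at least

$$\Big(\frac14-o(1)\Big)\frac{\ln\ln n}{\ln\ln\ln n}.$$

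Two obstacles stand in the way of such a bound.

**1.** In an undirected graph, an edge intended for one player is available to all the others, in both directions.

**2.** Every cheap equilibrium must be eliminated. Kawase and Makino (2013) showed that the equilibrium minimizing Rosenthal's potential can cost $\Omega(\sqrt{\log\log n})$ times the optimum. Their games are broadcast games, however, and so they also have cheap equilibria.

A simple example shows the second obstacle. A crowd of $m$ players must travel between two points. There is an old road of cost $1$ and a new road of cost $1-\gamma$. Every stretch of the old road is also needed by $y$ local players, where $y$ is much smaller than $m$.

| The crowd takes | Total cost | Potential (approximately) |
|---|---|---|
| the old road | $1$ | $\ln m$ |
| the new road | $2-\gamma$ | $(1-\gamma)\ln m+\ln y$ |

If $\gamma\ln m>\ln y$, the expensive outcome has the lower potential. Still, the crowd has no reason to leave the old road. Each member pays about $1/m$ there, and would pay $1-\gamma$ by moving alone.

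We add a team of *visitors* who make the crowd move. Some visitors are attracted to the old road while it is crowded. Their arrival draws others onto the new road, until that road is cheap enough for the crowd. Once the crowd has moved, all the visitors go home. Keeping such a team costs far more than either road. However, the team is never tied to one place, so a single team can serve a very large number of copies of the example, and its cost per copy becomes small. Nesting the example inside itself $J$ times gives a ratio of order $J$.

Section 2 gives the definitions and states the main theorem. Section 3 describes the nested roads, which play the role that the example of Kawase and Makino plays for potential minimizers. Section 4 adds the visitors. Their arrival one at a time, at prices $1,\frac12,\frac13,\dots$, is borrowed from the directed example of Anshelevich et al. Section 5 proves that the resulting game has a unique equilibrium, and that it is expensive. Section 6 considers $k>0$.

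## 2. Zero-cost implementation in networks

A *network design game* consists of a finite undirected graph with edge costs $c_e>0$ and of $n$ players, each with two distinct *terminals*. A strategy is a simple path between the player's terminals. In a profile $x$, the *load* $n_e(x)$ is the number of paths containing $e$. Player $i$ pays

$$C_i(x)=\sum_{e\in x_i}\frac{c_e}{n_e(x)}.$$

The *cost* $C(x)=\sum_i C_i(x)$ is the total cost of the edges in use, and $\mathrm{OPT}=\min_x C(x)$.

An *equilibrium* always means a pure Nash equilibrium. When one player changes his path, the potential $\Phi(x)=\sum_e c_eH(n_e(x))$ changes by exactly the change in his payment (Rosenthal, 1973). Hence equilibria exist. The *price of stability* of a game is the least value of $C(x)/\mathrm{OPT}$ over its equilibria.

The *length* of a path is the sum of its edge costs. The *price* of an edge $e$ for player $i$ is $c_e/(1+m)$, where $m$ is the number of other players using $e$. Prices are added along paths and walks. In equilibrium every player's path has minimum price for him. Therefore none of its subpaths has a higher price than a walk with the same ends.

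The following fact is standard.

**Lemma 1** *In an equilibrium, two paths that both contain the vertices $u$ and $v$ coincide between $u$ and $v$.*

**Proof:** Let $P,P'$ be the paths of players $i,i'$, and let $Q,Q'$ be their subpaths between $u$ and $v$. For a used edge put $w(e)=c_e/n_e(x)$. The price of $e$ for $i$ is $w(e)$ if $e\in P$, and is less than $w(e)$ if $e\in P'\setminus P$. Hence $w(Q)\le w(Q')$, strictly if $Q'$ has an edge outside $P$. By symmetry $w(Q')\le w(Q)$. So $Q'$ is contained in the simple path $P$, and thus $Q'=Q$. $\square$

Let $O$ be a set of profiles. Non-negative payment functions $V_1,\dots,V_n$ are a *$k$-implementation* of $O$ if, in the game with payoffs $V_i-C_i$, every profile $x$ of weakly undominated strategies satisfies $x\in O$ and $\sum_iV_i(x)\le k$. Suppose that there are at least two players, each with at least two strategies. Monderer and Tennenholtz (2004, Theorem 1) proved that the least $k$ for which a single profile $z$ has a $k$-implementation is

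$$k(z)=\sum_i\Big(C_i(z)-\min_{x_i}C_i(x_i,z_{-i})\Big).\tag{1}$$

Sets that can be implemented at no cost were studied by Chen et al. (2023). In our games they have a simple description.

**Proposition 1** *Under the same assumption, a set $O$ has a $0$-implementation if and only if it contains an equilibrium.*

**Proof:** If $O$ contains an equilibrium $z$, then $k(z)=0$ by (1).

Conversely, let $V$ be a $0$-implementation, and let $z$ minimize $\Phi$ among the undominated profiles. Then $z\in O$. Any strategy $x_i$ is equal to, or dominated by, an undominated strategy $x_i'$. Since $V\ge0$ and $V_i(x_i',z_{-i})=0$,

$$C_i(x_i,z_{-i})\ \ge\ C_i(x_i,z_{-i})-V_i(x_i,z_{-i})\ \ge\ C_i(x_i',z_{-i})\ \ge\ C_i(z).$$

The last inequality holds by the choice of $z$. Thus $z$ is an equilibrium. $\square$

So the best guarantee available to a party who pays nothing is the price of stability. Our main result is the following.

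**Theorem 1** *For every integer $J\ge1$ there is a network design game $\Gamma_J$, with at most $2^{7(67J)^J}$ players, that has a unique equilibrium. The cost of this equilibrium is at least $\frac J4\,\mathrm{OPT}$.*

**Corollary 1** *For all large $n$ there is an $n$-player network design game whose price of stability is at least $(\frac14-o(1))\ln\ln n/\ln\ln\ln n$. In this game, every set that has a $0$-implementation contains a profile costing at least this multiple of $\mathrm{OPT}$.*

Both statements are proved in Section 5.3.

## 3. Towers

Fix $J$ and let $\gamma=1/(2J)$. Put $y_0=0$ and $\ell_0=d_0=1$. For $j=1,\dots,J$, let $h_j$ be the least odd integer satisfying

$$h_j\ \ge\ \big(55(y_{j-1}+2)\big)^{4J},\tag{2}$$

and define

$$b_j=31h_j,\qquad y_j=b_jy_{j-1}+8h_j+12b_jh_j,\qquad \ell_j=b_j\ell_{j-1},\qquad d_j=(1-\gamma)^j\ell_j .$$

Note that $y_{j-1}\le h_j$. We write $Y=y_J$ and $L=\ell_J$.

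A *block* is a graph with two distinguished vertices, its *poles*. A block of level $0$ is a single edge of cost $1$. A block of level $j\ge1$ is a ring of $2b_j$ *links*. The ring has vertices $v_0,v_1,\dots,v_{2b_j}=v_0$, and link $\lambda$ has poles $v_{\lambda-1}$ and $v_\lambda$. Different links meet only at these vertices.

- Links $1,\dots,b_j$ are blocks of level $j-1$. They are the *children* of the block.
- Links $b_j+1,\dots,2b_j$ are single edges of cost $(1-\gamma)d_{j-1}$. Together they form the *chord*, whose length is $d_j$.

The poles of the block are $v_0$ and $v_{b_j}$. In terms of the example in the introduction, the children form the old road and the chord is the new road.

The level-$0$ blocks inside a level-$j$ block form a path of length $\ell_j$ between its poles. We call this path the *spine*. It passes through the poles of all the sub-blocks.

**Lemma 2** *Every simple path between the poles of a level-$j$ block, inside the block, has length between $d_j$ and $2d_j$. The length $d_j$ is attained.*

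**Proof:** For $j\ge1$ such a path is either the chord or a concatenation of pole-to-pole paths through all the children. By induction its length lies in $[d_j,\ell_j]$. Finally, $d_j\ge(1-j\gamma)\ell_j\ge\ell_j/2$. $\square$

The *tower* is the block of level $J$. Every block of level $j\ge1$ in the tower has $8h_j$ *residents*. These are players whose terminals are the poles of that block.

The spine of the tower connects all the residents at cost $L$. On the other hand, for each $j\ge1$ the chords of level $j$ have total length

$$(L/\ell_j)\,d_j=(1-\gamma)^jL\ \ge\ L/2.\tag{3}$$

Our goal is to force every resident onto the chord of his own block.

## 4. Visitors

### 4.1 Teams

Let $g$ be a block of level $j\ge1$ in the tower. Whenever such a block is fixed, we abbreviate

$$h=h_j,\qquad b=b_j,\qquad y=y_{j-1},\qquad d=d_{j-1}.$$

Consider the following walk on the ring of $g$. It starts at $v_0$ and treats the links in order. It crosses each child $h$ times, back and forth, and then crosses each chord edge $11h$ times. Both numbers are odd, so the walk advances by one link each time. It has $T=12bh$ steps. Denote its successive ring vertices by $w_0,\dots,w_T$.

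The *team* of $g$ consists of visitors $1,\dots,T$. The *link of* visitor $t$ is the link crossed in step $t$. His *rank* is $i$ if step $t$ is the $i$-th crossing of that link. He is a *tester* if the link is a child, and a *loader* if it is a chord edge. All testers precede all loaders.

By the recursion defining $y_j$, the residents and visitors of $g$ and of all its sub-blocks number $y_j$ in total.

Visitor $t$, of rank $i$, is assigned two thresholds:

| | $\mathrm{in}_t$ | $\mathrm{out}_t$ |
|---|---|---|
| tester | $d/(4h)$ | $d/(y+h+2-i)$ |
| loader | $(1-\gamma/2)\,d/i$ | $0$ |

Put $\beta_0=0$ and $\beta_t=\sum_{s\le t}(\mathrm{out}_s-\mathrm{in}_s)$.

**Lemma 3** *For $1\le t\le T$ we have $0<\beta_t\le YL$.*

**Proof:** Every threshold is at most $d\le L$, and $T\le Y$. This gives the upper bound.

For a tester, $\mathrm{out}_t\ge d/(y+h+1)\ge d/(3h)>\mathrm{in}_t$. So $\beta_t$ increases along the testers and decreases along the loaders, and it suffices to show $\beta_T>0$. We have

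$$\frac{\beta_T}{bd}=\sum_{m=y+2}^{y+h+1}\frac1m-\frac14-\Big(1-\frac\gamma2\Big)H(11h).$$

The sum is at least $\ln h-\ln(y+2)$, and $H(11h)\le\ln h+\ln11+1$. Since $\gamma/2=1/(4J)$, inequality (2) gives

$$\frac{\beta_T}{bd}\ \ge\ \frac\gamma2\ln h-\ln(y+2)-\ln 11-\frac54\ \ge\ \ln5-\frac54\ >\ 0.\qquad\square$$

We also define

$$\rho_t=\beta_{t-1}+2\beta_t+\mathrm{in}_t=2\beta_{t-1}+\beta_t+\mathrm{out}_t.\tag{4}$$

The two expressions agree by the definition of $\beta_t$. Lemma 3 gives $0<\rho_t\le4YL$.

### 4.2 The game $\Gamma_J$

Let

$$D=4Y^2L,\qquad M=3Y^2D,\qquad R=3YM/L=36Y^5.$$

Take $R$ disjoint copies of the tower, each with its own residents. The visitors are *not* copied. Each block $g$ of level at least $1$ has one team, which serves all its copies $g^1,\dots,g^R$. For every team we add the following vertices and edges.

- **Spurs.** For each copy $r$ and each $1\le t\le T$, add a vertex $p^r_t$. Join it to the vertex $w_t$ of copy $r$ by an edge of cost $2\beta_t$, called *spur $t$*. Let $p_0^r$ denote the vertex $w_0$ of copy $r$.
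- **Terminals.** Visitor $t$ has two new vertices $\sigma_t,\tau_t$ as his terminals. For every $r$, join $\sigma_t$ to $p^r_{t-1}$ and $\tau_t$ to $p^r_t$ by edges of cost $M$.
- **Homes.** Join $\sigma_t$ to $\tau_t$ by a new path of three edges, of costs $M,\rho_t,M$. The middle edge is the *home* of visitor $t$.

The edges at the visitors' terminals, all of cost $M$, are called *long*.

If we delete the visitors' terminals, the graph falls into connected components, which we call *sites*. A site is either a home or a copy of the tower together with its spurs. Every long edge joins a visitor's terminal to a site, and the two terminals of a visitor are adjacent to the same sites.

Every site has total cost at most $D$. Indeed, a home costs at most $4YL$. A tower costs at most $(J+1)L\le YL$, and it has at most $Y$ spurs, each of cost at most $2YL$.

There are at most $Y$ visitors, and at most $Y$ residents in each copy.

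## 5. The equilibrium

Throughout Sections 5.1 and 5.2 we fix an arbitrary equilibrium of $\Gamma_J$.

### 5.1 Long edges

The long edges join different copies, and they join distant parts of the same copy. We first show that nobody uses them for transit.

**Lemma 4** *No player's path contains a visitor's terminal as an interior vertex.*

**Proof:** We begin with the residents. Let $K$ be the set of copies having a resident who uses a long edge. For each $r\in K$ choose the first long edge on the path of one such resident. This edge is attached to the site of copy $r$, so the chosen edges are distinct. Each of them is used by at least one resident and by at most $Y$ visitors. Hence residents pay at least $M/(Y+1)$ for it.

At most $|K|Y$ residents use long edges. Each of them pays at most $D$ in total, since he could stay in his own site. Therefore $|K|M/(Y+1)\le|K|YD$. As $M>Y(Y+1)D$, the set $K$ is empty. So residents use no long edges, and every long edge has load at most $Y$.

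Call a visitor *stray* if his path contains a visitor's terminal as an interior vertex. We claim that each terminal of a stray visitor is itself an interior vertex of some path.

Suppose that this fails for his terminal $\sigma$; the case of $\tau$ is symmetric. Then nobody else uses an edge at $\sigma$, so he pays $M$ for his first edge. He also pays at least $2M/Y>D$ for the two long edges at an interior terminal, and these differ from his first and last edges. He could instead keep his last edge, and reach it by going from $\sigma$ directly to the site to which that edge is attached. Apart from the last edge, this has price at most $M+D$. The deviation is profitable, which proves the claim.

Let $Z$ be the set of stray visitors. By the claim, at least two long edges are in use at each of their $2|Z|$ terminals. These edges are distinct, so they cost at least $4M|Z|$. Every user of such an edge belongs to $Z$, since he either owns the terminal or passes through it. But a visitor pays at most $2M+D<4M$, since he can use his home. Hence $Z$ is empty. $\square$

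It follows that every resident stays in his own tower. Visitor $t$ of a team is either *at home*, where he pays $2M+\rho_t$, or *in copy $r$* for one $r$. In the latter case his path is

$$\sigma_t,\ p^r_{t-1},\ w_{t-1},\ \dots,\ w_t,\ p_t^r,\ \tau_t .$$

We call the part inside the tower, from $w_{t-1}$ to $w_t$, his *route*. The route of a resident is his whole path.

Nobody else uses the long edges of a visitor. Spur $t$ of a team can be used only by visitors $t$ and $t+1$ of that team. The spurs therefore tie each visitor to his predecessor, as follows.

**Lemma 5** *Fix a team, a visitor $t$ in it, and a copy $r$.*

*(a) Suppose that $t$ is at home, and that either $t=1$ or $t-1$ is in copy $r$. Then every route from $w_{t-1}$ to $w_t$ in copy $r$ has price at least $\mathrm{in}_t$ for him.*

*(b) Suppose that $t$ is in copy $r$, and that either $t=1$ or $t-1$ is not in copy $r$. Then the price of his route is at most $\mathrm{out}_t$.*

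**Proof:** Let $\pi$ be the price of the route in question. In case (a), moving to copy $r$ would cost him at most $2M+\beta_{t-1}+2\beta_t+\pi$. This must be at least $2M+\rho_t$. In case (b), he pays at least $2M+2\beta_{t-1}+\beta_t+\pi$. This must be at most $2M+\rho_t$. Both claims now follow from (4). $\square$

### 5.2 Closed blocks

The *members* of a block $g^r$ are the residents of $g^r$ and of its sub-blocks, together with those visitors of $g$ and of its sub-blocks who are in copy $r$. A block of level $j$ has at most $y_j$ members.

We say that $g^r$ is *closed* if the routes of its members lie inside $g^r$, and no other route uses an edge of $g^r$. By Section 5.1, every copy of the whole tower is closed.

Let $g$ have level at least $1$. A member of $g^r$ is *local* to a link of $g^r$ if he is a member of that link (when it is a child), or if he belongs to the team of $g$ and it is his link. Every member of $g^r$ other than its own $8h$ residents is local to exactly one link, and that link contains both ends of his route. At most $y+h\le2h$ players are local to a child, and at most $11h$ are local to a chord edge.

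**Lemma 6** *If $g^r$ is closed, then the route of every player who is local to a link of $g^r$ lies inside that link.*

**Proof:** Suppose that a player local to link $\lambda$ uses an edge outside it. His route is a simple path in $g^r$ with both ends in link $\lambda$. It therefore contains a *detour*: a subpath between the two poles of $\lambda$ that crosses each of the other $2b-1$ links from pole to pole.

All players who make detours are local to the same link. To see this, suppose that a player local to $\lambda'\ne\lambda$ makes one too. He travels between the poles of $\lambda'$ outside $\lambda'$, whereas the first player travels between them inside $\lambda'$. This contradicts Lemma 1.

Hence an edge of $g^r$ is used only by residents of $g^r$, by players local to its own link, and by players local to $\lambda$. Its load is at most $8h+11h+11h=30h$. By Lemma 2, crossing a link takes length at least $(1-\gamma)d\ge d/2$. So the price of the detour is at least

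$$\frac{(2b-1)\,d}{60h}=\frac{(62h-1)\,d}{60h}>d .$$

But the poles of $\lambda$ are joined inside $\lambda$ by a path of length at most $d$. This contradicts the equilibrium condition. $\square$

The next lemma is the main step.

**Lemma 7** *Let $g$ have level at least $1$, and suppose that $g^1,\dots,g^R$ are all closed. Then the whole team of $g$ is at home, the residents of every $g^r$ use its chord, and all the children of every $g^r$ are closed.*

**Proof:** By Lemma 1 the residents of $g^r$ all use one path. This path lies in $g^r$, so it is either the chord or a path through all the children. Call copy $r$ *new* in the first case and *old* in the second. Below, "visitor" refers to the team of $g$. By Lemma 6, every visitor who is in a copy stays inside his link.

*Step 1. If a loader $t$ is in copy $r$, then so is visitor $t-1$.*

His route has positive price and $\mathrm{out}_t=0$, so this follows from Lemma 5(b). Consequently all the loaders before $t$, and the last tester, are in copy $r$.

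*Step 2. No visitor is in a new copy.*

Suppose otherwise. Let $t$ be the first visitor who is in the new copy $r$, and let $i$ be his rank. By Step 1 he is a tester. The residents of $g^r$ do not use his link. Its edges are used only by its own members, of whom there are at most $y$, and by its testers of rank at least $i$. By Lemma 2 his route has price at least

$$\frac d{y+h+1-i}>\mathrm{out}_t .$$

This contradicts Lemma 5(b).

*Step 3. Let copy $r$ be old, and let $t$ be at home. Then $t>1$, and $t-1$ is not in copy $r$.*

Suppose instead that $t=1$ or that $t-1$ is in copy $r$. If $t$ is a tester, he can follow the $8h$ residents of $g^r$ through his link. By Lemma 2 this route has price at most $2d/(8h+1)<\mathrm{in}_t$.

If $t$ is a loader of rank $i$, then by Step 1 the $i-1$ earlier loaders of his link are in copy $r$. They use his chord edge, so its price for him is at most $(1-\gamma)d/i<\mathrm{in}_t$.

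In both cases Lemma 5(a) is violated.

*Step 4. Visitor $T$ is not in an old copy.*

Suppose that he is in the old copy $r$. By Step 1 all the loaders are in copy $r$. The price of the chord for a resident of $g^r$ is then at most $b(1-\gamma)d/(11h+1)$. Every edge of a child has load at most $8h+h+y\le10h$, so by Lemma 2 this resident currently pays at least $bd/(10h)$. He gains by moving to the chord, a contradiction.

We now combine the steps. Suppose that some visitor is away from home, and let $t$ be the last one. By Step 2 he is in an old copy. By Step 4, $t<T$. Then $t+1$ is at home, contrary to Step 3. So the whole team is at home. Applying Step 3 to visitor $1$ shows that there is no old copy.

Finally, the residents of $g^r$ use only its chord, and the team of $g$ has no routes. All the remaining members of $g^r$ are members of its children, and they stay in their own children by Lemma 6. Since $g^r$ is closed, so is each of its children. $\square$

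### 5.3 The price of stability

**Proof of Theorem 1:** Apply Lemma 7 from level $J$ down to level $1$. In every equilibrium, every visitor is at home and every resident uses the chord of his own block. This determines the profile. An equilibrium exists, so it is unique. It uses all the chords in all the copies, so by (3) its cost is at least $RJL/2$.

Let $z$ be the profile in which every resident uses the spine and every visitor is at home. Then

$$\mathrm{OPT}\ \le\ C(z)\ \le\ RL+Y(2M+D)\ <\ RL+3YM\ =\ 2RL.\tag{5}$$

The ratio is therefore at least $J/4$.

It remains to count the players. From $y_{j-1}\le h_j$ we get $y_j+2\le413h_j^2$. Also $h_j\le2(55(y_{j-1}+2))^{4J}$. Since $y_{j-1}+2\ge2$,

$$y_j+2\ \le\ 1652\,\big(55(y_{j-1}+2)\big)^{8J}\ \le\ (y_{j-1}+2)^{11+56J}\ \le\ (y_{j-1}+2)^{67J}.$$

Thus $Y\le2^{(67J)^J}$. The number of players is at most $RY+Y\le37Y^6\le Y^7$. $\square$

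**Proof of Corollary 1:** Let $J$ be the largest integer with $7(67J)^J\le\log_2n$. Then $J=(1+o(1))\ln\ln n/\ln\ln\ln n$. Add players to $\Gamma_J$ until there are $n$. Give the new players terminals on a separate triangle, whose total cost is smaller than the slack in (5). Every equilibrium of the enlarged game restricts to the equilibrium of $\Gamma_J$, so the ratio is still at least $J/4$. Every player has at least two strategies, so the second statement follows from Proposition 1. $\square$

## 6. Small payments

In $\Gamma_J$, the cheap network is unstable only because of the visitors, and they are few. A party who is willing to pay a little can therefore do much better than a party who pays nothing.

**Theorem 2** *In $\Gamma_J$ there is a profile $z$ with $C(z)\le4\,\mathrm{OPT}$ and $k(z)\le\mathrm{OPT}/Y^2$.*

**Proof:** Let $z$ be the profile used in (5). In any profile, a resident of the level-$J$ block of copy $r$ either uses a path of length at least $d_J\ge L/2$ in that copy, or uses a long edge attached to its site. Hence $\mathrm{OPT}\ge RL/2=18Y^5L$, and (5) gives $C(z)\le4\,\mathrm{OPT}$.

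We bound $k(z)$ using (1). A resident pays at most $L$ in $z$. Leaving his site requires an unused long edge, which costs more. A path inside his site traverses in full every chord that it uses. A chord of level $j$ is unused, so its price is $d_j$. The spine of the same block has price at most $2d_j/(8h_j)<d_j$. Replacing each chord by the corresponding spine gives a walk that is no more expensive and that contains his current path. So no resident can gain by deviating.

A visitor pays at most $2M+D$ in $z$. Each of his paths has price at least $2M$, because nobody else uses the edges at his terminals. So he can gain at most $D$. Altogether $k(z)\le YD=4Y^3L\le\mathrm{OPT}/Y^2$. $\square$

Since $Y\to\infty$ with $J$, a vanishing fraction of the optimal cost improves the implemented network by an unbounded factor.

## 7. Conclusions, discussion and further research

We have shown that the price of stability of undirected network design is not bounded by any constant. Consequently, promises that never have to be honored cannot guarantee a constant-factor approximation of the optimal network. Combined with the upper bound of *Random Group Rerouting* (2026), our theorem places the worst-case ratio between $\Omega(\log\log n/\log\log\log n)$ and $O((\log\log n)^2)$. It is thus $(\log\log n)^{\Theta(1)}$, compared with $\Theta(\log n)$ in directed graphs and $\Theta(1)$ in broadcast games. Our proof does not use the upper bound, and we do not determine the exact order of growth.

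The construction turns a move that only a large group could profitably make into a sequence of profitable moves by single players. The order of these moves matters. Visitors leave in the order in which they arrive, so the testers can make it worthwhile for the loaders to come without being held in place by them afterwards. The same device may be useful in other potential games in which the potential minimizer is known to be inefficient but the price of stability is unknown.

Several questions remain. Each visitor needs two terminals of his own, so our result does not cover multicast games, where a constant bound is still possible. We have considered pure equilibria only. Monderer and Tennenholtz showed that an implementation device makes every correlated equilibrium implementable at no cost, and we do not know whether such a device can always obtain a constant-factor network. Finally, Theorem 2 shows that our games give no lower bound when $k$ is a fixed fraction of the optimum. Augustine et al. (2011) studied the subsidies needed to stabilize a given network. It would be interesting to know whether, for every $\epsilon>0$, a budget of $\epsilon\,\mathrm{OPT}$ always implements some network whose cost is within a factor of the optimum that depends only on $\epsilon$.
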